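\documentclass[a4paper,oneside,11pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{question}{Question}

\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\out}{\mathrm{Out}}
\newcommand{\autN}{\mathrm{Aut}(F_N)}
\newcommand{\outN}{\mathrm{Out}(F_N)}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
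\newcommand{\AF}{\mathcal{AF}_N}
\DeclareMathOperator{\Av}{Av}

\title{On quasi-isometric embeddings of $\aut(F_N)$ and $\out(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that for $N\ge 4$ the group $\outN$ does not embed quasi-isometrically in any $\CAT$ space, any finite product of hyperbolic spaces, or any hierarchically hyperbolic space, and that for $N\ge 5$ it does not embed quasi-isometrically in $L^1$. No equivariance is assumed. The same statements hold for $\autN$ when $N\ge 3$ and $N\ge 4$ respectively. Thus, in contrast to mapping class groups, these groups have word metrics that cannot be recovered from finitely many Lipschitz projections to hyperbolic spaces, nor from any number of projections to trees.
\end{abstract}

\section{Introduction}

A map $f\colon X\to Y$ of metric spaces is a \emph{quasi-isometric embedding} if there is a constant $A\geq 1$ such that
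\[ A^{-1}d(x,x')-A\ \le\ d(f(x),f(x'))\ \le\ A\,d(x,x')+A \]
for all $x,x'\in X$. When $X$ is a finitely generated group and $Y$ is a product of simpler spaces, such a map amounts to a formula for word length. The model is the distance formula of Masur and Minsky \cite{MM}, which estimates word length in a mapping class group by adding up distances in the curve graphs of subsurfaces. It leads to the following theorem.

\begin{thmA}[Bestvina--Bromberg--Fujiwara \cite{BBF}, Hume \cite{Hume}]\label{t:mcg}
The mapping class group of an orientable surface of finite type embeds quasi-isometrically in a finite product of hyperbolic spaces, and indeed in a finite product of trees.
\end{thmA}

A finite product of trees is a $\CAT$ space in its $\ell^2$ metric and a subset of $L^1$ in its $\ell^1$ metric, so mapping class groups embed in both kinds of space. The groups $\GL(m,\Z)$ also embed in $\CAT$ spaces, by the work of Lubotzky, Mozes and Raghunathan \cite{LMR}.

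Much effort has gone into building a parallel theory for $\autN$ and $\outN$. The free factor and free splitting graphs of $\outN$ are hyperbolic \cite{BF, HM1}, and by using subfactor projections Bestvina and Feighn \cite{BF2} made $\outN$ act on a finite product of hyperbolic spaces so that every exponentially growing automorphism has positive translation length. Bestvina, Bridson and Wade \cite{BBW} found that the free factor graph $\AF$ of $\autN$ is not hyperbolic, because it contains quasi-flats spanned by an inner automorphism $\ad_b$ and an automorphism that fixes $b$. They also constructed a Lipschitz coordinate that measures twisting about any filling element $b$. No distance formula has emerged from these constructions (see \cite{QR} for some of the difficulties), and its absence is regarded as a principal reason why the word metric on $\outN$ is so little understood; see for example the introduction of \cite{GH}.

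We shall prove that there is no analogue of Theorem \ref{t:mcg}, whatever hyperbolic spaces and whatever projections one uses.

\begin{thmA}\label{t:cat}
Let $\Gamma$ be $\autN$ with $N\ge 3$, or $\outN$ with $N\ge 4$. Then $\Gamma$ does not embed quasi-isometrically in
\begin{enumerate}[\rm(1)]
\item any $\CAT$ space;
\item any finite product of Gromov-hyperbolic spaces;
\item any coarse median space of finite rank, and in particular any hierarchically hyperbolic space.
\end{enumerate}
\end{thmA}

The spaces in (1) and (2) need not be proper or finite dimensional, and $\Gamma$ need not act on them.

\begin{corA}\label{c:main}
If $\Gamma$ is as in Theorem \ref{t:cat}, then $\Gamma$ does not embed quasi-isometrically in any mapping class group, any $\CAT$ group, or any $\GL(m,\Z)$. The group $\autN$ embeds quasi-isometrically in a finite product of hyperbolic spaces if and only if $N\le 2$.
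\end{corA}

One might hope to rescue a distance formula by summing over infinitely many trees, or by counting separating walls. Any formula of this kind gives an embedding in $L^1$. Our second theorem excludes these too.

\begin{thmA}\label{t:L1}
Let $\Gamma$ be $\autN$ with $N\ge 4$, or $\outN$ with $N\ge 5$. Then $\Gamma$ does not embed quasi-isometrically in $L^1$. More generally, it does not embed quasi-isometrically in any complex uniformly convex Banach space.
\end{thmA}

Every median metric space embeds isometrically in an $L^1$ space \cite{CDH}, so Theorem \ref{t:L1} covers all $\CAT$ cube complexes with the combinatorial metric, including those of infinite dimension. The Banach spaces that it covers also include the trace class and all Banach lattices of finite cotype (Section \ref{s:background}).

Since $\outN$ is exact \cite{BGH}, it does embed \emph{coarsely} in Hilbert space. So the obstruction has to be a quantitative one, and we obtain explicit bounds on the compression $\rho_f(r)=\inf\{d(f(g),f(g')) : d(g,g')\ge r\}$.

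\begin{thmA}\label{t:quant}
\begin{enumerate}[\rm(1)]
\item Let $\Gamma$ be as in Theorem \ref{t:cat}. Every Lipschitz map $f$ from $\Gamma$ to a $\CAT$ space or to a finite product of hyperbolic spaces satisfies
\[ \int_1^\infty \Big(\frac{\rho_f(r)}{r}\Big)^2\,\frac{dr}{r}<\infty. \]
No asymptotic cone of $\Gamma$ has a bi-Lipschitz embedding in a $\CAT$ space.
\item Let $\Gamma$ be as in Theorem \ref{t:L1}. Every Lipschitz map $f\colon\Gamma\to L^1$ satisfies
\[ \liminf_{r\to\infty}\ \frac{\rho_f(r)}{r}\,\sqrt{\frac{\log r}{\log\log r}}<\infty. \]
No asymptotic cone of $\Gamma$ has a bi-Lipschitz embedding in $L^1$.
\end{enumerate}
\end{thmA}

By contrast, the asymptotic cones of mapping class groups are bi-Lipschitz equivalent to median spaces \cite{BDS}.

The closest earlier result is Gersten's theorem \cite{Ger} that the groups in Theorem \ref{t:cat} do not act properly and cocompactly on $\CAT$ spaces. His proof compares translation lengths, so it needs an action; most mapping class groups have no such action either \cite{KL}, and yet they embed. The Dehn functions of $\autN$ and $\outN$ are exponential for $N\ge 3$ (see \cite{BV}), so these groups are not quasi-isometric to $\CAT$ spaces, but the example of $\GL(3,\Z)$ shows that this does not prevent an embedding. Munro and Petyt \cite{MP} use branching flats to show that many free-by-cyclic groups are not coarse median; this too concerns the group itself rather than the spaces it embeds in. The classical example of a group with no quasi-isometric embedding in a $\CAT$ space \cite{Pauls} or in $L^1$ \cite{CK} is the Heisenberg group. It is of no help here, because solvable subgroups of $\outN$ are virtually abelian \cite{BFH}.

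Our flats, like those of \cite{BBW}, are spanned by an inner automorphism $\ad_a$ and automorphisms fixing $a$, but we take $a$ to be primitive rather than filling. Think of $\ad_a$ as the vertical direction. The relation at the heart of Gersten's argument says that certain sloping lines in the flat are conjugate to a horizontal one. Geometrically, each of these sloping lines runs alongside a horizontal line in another flat, where the same thing happens again. We isolate this self-similarity in the notion of a \emph{tilting family}. A horizontal direction is an average of sloping ones, so convexity in the target forces a Lipschitz map to stretch some sloping direction by a definite amount more than it stretches the horizontal, unless it collapses the vertical. This gain can be repeated at every scale, which is incompatible with being Lipschitz.

For $\CAT$ targets this is the argument that is used for diamond and Laakso graphs \cite{Laakso, LP, NR}. It fails for $L^1$, in which those graphs embed. For Theorem \ref{t:L1} we tilt planes instead of lines. The resulting configuration is akin to the two-dimensional diamonds of Lee and Sidiropoulos \cite{LS}, who proved a bound of the same shape as Theorem \ref{t:quant}(2) by analysing cuts. We argue differently, applying the complex convexity of $L^1$ \cite{Glo} to a discrete Cauchy--Riemann operator.

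Section \ref{s:background} collects the facts that we need about the targets. Tilting families are constructed in Section \ref{s:tilting}, Theorem \ref{t:cat} is proved in Section \ref{s:lines}, and Theorem \ref{t:L1} is proved in Section \ref{s:planes}. Our results leave open the case of $\out(F_3)$ and, for $L^1$, the cases of $\aut(F_3)$ and $\out(F_4)$. These and other problems are listed in Section \ref{s:last}.

\section{Background}\label{s:background}

Finitely generated groups carry left-invariant word metrics $d(g,g')=|g^{-1}g'|$. Hyperbolic and coarse median spaces are taken to be geodesic, and finite products are given the $\ell^2$ metric; any other $\ell^p$ metric is bi-Lipschitz equivalent to it. Automorphisms are composed as functions and $\ad_w(x)=wxw^{-1}$, so that $\phi\,\ad_w\,\phi^{-1}=\ad_{\phi(w)}$.

An element $g$ is \emph{undistorted} if there is $c>0$ such that $|g^n|\ge cn$ for all $n\geq 1$.

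\begin{theorem}[Alibegovi\'c \cite{Ali}]\label{t:ali}
Every element of infinite order in $\outN$ is undistorted.
\end{theorem}

Homomorphisms are Lipschitz, so an element with undistorted image is itself undistorted. Extending automorphisms by the identity on a new generator gives an injection $\autN\to\out(F_{N+1})$. Hence Theorem \ref{t:ali} also holds in $\autN$, and in every finitely generated subgroup of either group.

\subsection{Quadrilaterals}

We say that a metric space has \emph{short diagonals} if there is $\kappa\ge 0$ such that any four points $y_1,y_2,y_3,y_4$ satisfy
\begin{equation}\label{e:quad}
\sqrt{d(y_1,y_3)^2+d(y_2,y_4)^2}\ \le\ 2\max_i d(y_i,y_{i+1})+\kappa \qquad (\text{indices mod }4).
\end{equation}
The following fact is standard.

\begin{lemma}\label{l:quad}
$\CAT$ spaces and finite products of hyperbolic spaces have short diagonals.
\end{lemma}

\begin{proof}
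In a $\CAT$ space let $m$ be the midpoint of $[y_1,y_3]$. For $i=2,4$, comparison with the plane gives
\[ d(y_i,m)^2\le \tfrac12 d(y_i,y_1)^2+\tfrac12 d(y_i,y_3)^2-\tfrac14 d(y_1,y_3)^2. \]
As $d(y_2,y_4)^2\le 2d(y_2,m)^2+2d(y_4,m)^2$, we obtain $d(y_1,y_3)^2+d(y_2,y_4)^2\le\sum_i d(y_i,y_{i+1})^2$. This implies \eqref{e:quad} with $\kappa=0$.

Four points in a $\delta$-hyperbolic space can be mapped to a metric tree so that their distances change by an additive error depending only on $\delta$ \cite[Chapter 2]{GdlH}. Doing this in each factor, we map four points of a finite product of hyperbolic spaces to a product of trees with bounded additive error. A product of trees is $\CAT$, so \eqref{e:quad} holds for a suitable $\kappa$.
\end{proof}

All that we need to know about coarse median spaces is contained in the next statement.

\begin{theorem}[Bowditch \cite{Bow1,Bow2}]\label{t:bow}
Every asymptotic cone of a coarse median space of finite rank is bi-Lipschitz equivalent to a $\CAT$ space.
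\end{theorem}

Indeed, such a cone is bi-Lipschitz equivalent to a complete connected median metric space of finite rank \cite{Bow2}, and any such space carries a bi-Lipschitz equivalent $\CAT$ metric \cite{Bow1}. Hierarchically hyperbolic spaces are coarse median of finite rank by \cite[Section 7]{BHS}.

\subsection{Complex convexity}

A complex Banach space $X$ is \emph{complex uniformly convex} if for every $\varepsilon>0$ there is $\delta(\varepsilon)>0$ with the following property: if $u,w\in X$ and $R>0$ satisfy $\|w\|\ge\varepsilon R$ and $\|u+\zeta w\|\le R$ for all complex numbers $|\zeta|\le 1$, then $\|u\|\le(1-\delta(\varepsilon))R$.

Globevnik \cite{Glo} proved that complex $L^1$ has this property. So does the dual of any $C^*$-algebra, by a theorem of Haagerup, and so does the complexification of any Banach lattice of finite cotype after an equivalent renorming; both facts are in \cite{DGT}. Real $L^1$ is a subspace of complex $L^1$, so from now on $L^1$ means the space of complex-valued integrable functions on an arbitrary measure space. We include a proof of the quantitative statement that we shall use.

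\begin{lemma}\label{l:L1}
If $u,w\in L^1$ and $\|u+\zeta w\|\le R$ for all $|\zeta|\le 1$, then $\|u\|^2+\frac14\|w\|^2\le R^2$.
\end{lemma}

\begin{proof}
We claim that complex numbers $z,y$ satisfy
\[ \tfrac14\sum_{l=0}^3|z+i^ly|\ \ge\ \sqrt{|z|^2+\tfrac14|y|^2}. \]
After multiplying both by a unit we may assume that $z$ is real. Write $y=\alpha+i\beta$. Then $|z+y|+|z-y|=|z+y|+|z-\bar y|\ge 2\sqrt{z^2+\beta^2}$, and similarly $|z+iy|+|z-iy|\ge 2\sqrt{z^2+\alpha^2}$. The triangle inequality for $(z,\alpha,0)$ and $(z,0,\beta)$ in $\R^3$ shows that the two square roots add up to at least $\sqrt{4z^2+|y|^2}$, which proves the claim. Integrating, and using the triangle inequality for the $\R^2$-valued function $(|u|,\frac12|w|)$, we get
\[ R\ \ge\ \int\sqrt{|u|^2+\tfrac14|w|^2}\ \ge\ \sqrt{\|u\|^2+\tfrac14\|w\|^2}. \qedhere \]
\end{proof}

\section{Tilting families in $\autN$ and $\outN$}\label{s:tilting}

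Throughout, $k\in\{1,2\}$. We write points of $\Z^k\times\Z$ as $(p,z)$, give this lattice the $\ell^1$ metric, and call the last coordinate \emph{vertical}. Define linear forms $\lambda_0,\dots,\lambda_k$ on $\Z^k$ by
\[ \lambda_0(p)=-(p_1+\dots+p_k),\qquad \lambda_j(p)=p_j\quad(1\le j\le k). \]
What matters about them is that they are the vertices of a simplex with $0$ in its interior.

\begin{definition}[Tilting family]\label{d:tilt}
A \emph{tilting family of dimension $k$} in a metric space $Y$ is a non-empty set $\cF$ of maps $\Z^k\times\Z\to Y$ for which there is a constant $L>0$ such that:
\begin{enumerate}[\rm(T1)]
\item every $F\in\cF$ is $L$-Lipschitz;
\item if $F\in\cF$, then the composition of $F$ with any translation of $\Z^k\times\Z$ lies in $\cF$;
\item for every $F\in\cF$ and $j\in\{0,\dots,k\}$ there is $F'\in\cF$ such that
\[ d\big(F(p,\lambda_j(p)),\,F'(p,0)\big)\le L\qquad\text{for all }p\in\Z^k. \]
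\end{enumerate}
The \emph{height function} of $\cF$ is $h(n)=\inf_{F\in\cF}d(F(0,0),F(0,n))$. The family is \emph{non-degenerate} if $\liminf_{n\to\infty} h(n)/n>0$.
\end{definition}

By (T2), the endpoints of every vertical segment of length $n$ are mapped at least $h(n)$ apart by every member of $\cF$.

\begin{lemma}\label{l:push}
Let $\cF$ be a tilting family in $Y$, and suppose that $f\colon Y\to Y'$ satisfies $d(f(y),f(y'))\le A\,d(y,y')+A$ for all $y,y'$. Then $\{f\circ F: F\in\cF\}$ is a tilting family in $Y'$. It is non-degenerate if $\cF$ is non-degenerate and $f$ is a quasi-isometric embedding.
\end{lemma}

\begin{proof}
Distinct points of the lattice are at distance at least $1$, so (T1) and (T3) hold with constant $AL+A$. The rest is immediate.
\end{proof}

\subsection{The groups $H_k$}

Let $a,x_0,\dots,x_k$ be a basis of $F_{k+2}$. For $p\in\Z^k$ define $\tau(p)\in\aut(F_{k+2})$ by
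\[ \tau(p)\colon\quad a\mapsto a,\qquad x_j\mapsto x_j\,a^{\lambda_j(p)}\quad(0\le j\le k). \]
Then $\tau$ is a homomorphism, and its image commutes with $e:=\ad_a$. Let $H_k\cong F_{k+2}\rtimes\Z^k$ be the group generated by $\tau(\Z^k)$ and the inner automorphisms. Putting $c_j=\ad_{x_j}^{-1}$, we have
\begin{equation}\label{e:conj}
c_j\,\tau(p)\,c_j^{-1}=\ad_{x_j^{-1}}\,\ad_{\tau(p)(x_j)}\,\tau(p)=\tau(p)\,e^{\lambda_j(p)}.
\end{equation}

\begin{remark}
The group $H_1$ is Gersten's group, and for $k=1$ the identity \eqref{e:conj} is the relation used in \cite{Ger}. To recover his presentation, note that in the basis $a$, $b=x_0^{-1}$, $c=x_0^{-1}x_1$ the automorphism $e^{-1}\tau(1)$ is $a\mapsto a$, $b\mapsto ba$, $c\mapsto ca^2$.
\end{remark}

\begin{proposition}\label{p:family}
Let $\Gamma$ be a finitely generated group and let $H_k\to\Gamma$ be a homomorphism under which the image of $e$ is undistorted. Then $\Gamma$ contains a non-degenerate tilting family of dimension $k$, and so does every asymptotic cone of $\Gamma$.
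\end{proposition}

\begin{proof}
We use the same names for elements of $H_k$ and their images. For $g\in\Gamma$ let
\[ F_g(p,z)=g\,\tau(p)\,e^z. \]
As $(p,z)\mapsto\tau(p)e^z$ is a homomorphism and the metric is left-invariant, these maps satisfy (T1) and (T2). By \eqref{e:conj},
\[ F_g(p,\lambda_j(p))=g\,c_j\,\tau(p)\,c_j^{-1}=F_{gc_j}(p,0)\,c_j^{-1}, \]
so (T3) holds once $L\ge\max_j|c_j|$. The height function is $h(n)=|e^n|$, so the family is non-degenerate.

Now consider the asymptotic cone defined by an ultrafilter $\omega$ and scaling constants $r_l\to\infty$, and put $n_l=\lceil r_l\rceil$. For each sequence $(g_l)$ representing a point of the cone, take the map
\[ (p,z)\mapsto \lim\nolimits_\omega F_{g_l}(n_lp,n_lz). \]
These maps satisfy (T1) and (T2). Replacing $(g_l)$ by $(g_lc_j)$ gives (T3), now with distance $0$. The height function is $n\mapsto\lim_\omega|e^{n_ln}|/r_l$, which is bounded below by a positive multiple of $n$.
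\end{proof}

\begin{corollary}\label{c:family}
Let $\Gamma$ be $\autN$ with $N\ge k+2$, or $\outN$ with $N\ge k+3$. Then $\Gamma$ and all of its asymptotic cones contain non-degenerate tilting families of dimension $k$.
\end{corollary}

\begin{proof}
Extending by the identity on the remaining generators embeds $H_k<\aut(F_{k+2})$ in $\Gamma$. The element $e$ has infinite order, so it is undistorted by Theorem \ref{t:ali} and the remarks following it.
\end{proof}

\begin{remark}\label{r:IA}
Proposition \ref{p:family} also applies to $H_k$ itself, and to the Torelli subgroup $\IA_N<\autN$ when $N\ge k+3$. For the latter, replace $a$ throughout by the commutator of two basis elements other than the $x_j$. The proofs below therefore show that the conclusions of Theorem \ref{t:cat} hold for Gersten's group and for $\IA_N$ with $N\ge 4$, and that those of Theorem \ref{t:L1} hold for $H_2\cong F_4\rtimes\Z^2$ and for $\IA_N$ with $N\ge5$.
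\end{remark}

\section{Maps to $\CAT$ and hyperbolic spaces}\label{s:lines}

When $k=1$ the two tilts are $\lambda_0(p)=-p$ and $\lambda_1(p)=p$. A horizontal segment is then a diagonal of a square whose sides are tilted and whose other diagonal is vertical.

\begin{proposition}\label{p:lines}
If $Y$ has short diagonals, then the height function of any tilting family of dimension $1$ in $Y$ satisfies
\[ \sum_{l\ge1}\Big(\frac{h(2^l)}{2^l}\Big)^2<\infty. \]
In particular, the family is degenerate.
\end{proposition}

\begin{proof}
Let $M(n)=\sup_{F\in\cF}d(F(0,0),F(n,0))$, so that $M(n)\le Ln$. By (T2) and (T3), for every $F\in\cF$ and every $(p,z)$,
\[ d\big(F(p,z),\,F(p+n,z\pm n)\big)\le M(n)+2L. \]
Apply \eqref{e:quad} to the points
\[ y_1=F(0,0),\quad y_2=F(n,n),\quad y_3=F(2n,0),\quad y_4=F(n,-n). \]
All four sides have length at most $M(n)+2L$, and $d(y_2,y_4)\ge h(2n)$. Taking the supremum over $F$ gives
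\[ \sqrt{M(2n)^2+h(2n)^2}\le 2M(n)+4L+\kappa. \]
Put $\mu_l=M(2^l)/2^l\le L$ and $\eta_l=h(2^l)/2^l$, and let $C=2L+\kappa/2$. With $n=2^l$ the last inequality becomes
\[ \mu_{l+1}^2+\eta_{l+1}^2\ \le\ (\mu_l+C2^{-l})^2\ \le\ \mu_l^2+(2LC+C^2)\,2^{-l}. \]
Summing over $l\ge 0$ we obtain $\sum_{l\ge1}\eta_l^2\le L^2+2(2LC+C^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cat} and Theorem \ref{t:quant}(1)]
By Corollary \ref{c:family}, the group $\Gamma$ and each of its asymptotic cones contain a non-degenerate tilting family of dimension $1$. By Lemma \ref{l:push} and Proposition \ref{p:lines}, none of these spaces embeds quasi-isometrically in a space with short diagonals. In view of Lemma \ref{l:quad}, this proves parts (1) and (2) of Theorem \ref{t:cat}, as well as the assertion about cones in Theorem \ref{t:quant}(1).

A quasi-isometric embedding of $\Gamma$ in a coarse median space of finite rank would induce a bi-Lipschitz embedding of asymptotic cones. By Theorem \ref{t:bow} this would embed a cone of $\Gamma$ in a $\CAT$ space, which we have just excluded. This proves part (3).

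Finally, let $f$ be a Lipschitz map from $\Gamma$ to a space with short diagonals, and choose $c>0$ with $|e^n|\ge cn$. The family $\{f\circ F_g\}$ has height function at least $\rho_f(cn)$, so $\sum_l(\rho_f(c2^l)/2^l)^2<\infty$. As $\rho_f$ is non-decreasing, the integral in Theorem \ref{t:quant}(1) converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Each group named in the first sentence embeds quasi-isometrically in a $\CAT$ space. For mapping class groups this is Theorem \ref{t:mcg}. For $\GL(m,\Z)$ it follows from \cite{LMR} if $m\ge3$, and the group is virtually free if $m\le 2$. For the second sentence, $\aut(F_1)$ is finite and $\aut(F_2)$ is commensurable with the mapping class group of a twice-punctured torus, so Theorem \ref{t:mcg} applies. The case $N\ge3$ is Theorem \ref{t:cat}.
\end{proof}

\section{Maps to $L^1$}\label{s:planes}

In this section $X$ is a complex Banach space and $\cF$ is a tilting family of dimension $2$ in $X$. After rescaling we may assume that $L=1$. The idea is visible for a linear map $F\colon\Z^3\to X$. Attach to the horizontal plane the vector $u=F(e_1)+iF(e_2)$, where $e_1,e_2,e_3$ is the standard basis, and let $v=F(e_3)$. The corresponding vector for the $j$-th tilted plane is $u+\zeta_jv$, where $\zeta_j=\lambda_j(e_1)+i\lambda_j(e_2)$. Thus
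\[ \zeta_0=-1-i,\qquad\zeta_1=1,\qquad\zeta_2=i. \]
The sides of the triangle with these vertices are at distance at least $1/\sqrt5$ from $0$, so the triangle contains the disc $|\zeta|\le\frac13$. Complex convexity then makes one of the vectors $u+\zeta_jv$ definitely longer than $u$. Our maps are not linear, so we replace their values on the basis by averages of differences.

\subsection{Averaged derivatives}

Let $Q_n=\{0,\dots,n-1\}^2$. For a map $G\colon\Z^2\to X$ define
\[ D_n(G)=\frac1{n^2}\sum_{p\in Q_n}\Big(G(p+e_1)-G(p)+i\big(G(p+e_2)-G(p)\big)\Big). \]
The sum telescopes to $\sum_{l=0}^{n-1}\big(G(n,l)-G(0,l)+i(G(l,n)-G(l,0))\big)$, which involves $4n$ values of $G$. Hence
\begin{equation}\label{e:stable}
\|D_n(G)-D_n(G')\|\le\frac4n\,\sup_p\|G(p)-G'(p)\|.
\end{equation}
The quantity that we shall follow through the scales is
\[ M(n)=\sup_{F\in\cF}\|D_n(F(\cdot,0))\|. \]
By (T1) we have $0\le M(n)\le 2$.

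Fix integers $m\ge K\ge2$ and consider the tall box
\[ B=Q_{Km}\times\{0,\dots,K^2m-1\}\subset\Z^3. \]
We write $\Av\Phi$ for the average over $B$ of a function $\Phi\colon\Z^3\to X$. Translating $B$ by a unit vector removes one layer and adds another, and a layer makes up a proportion at most $1/(Km)$ of $B$. So for $s\in\Z^3$,
\begin{equation}\label{e:shift}
\|\Av\Phi(\cdot+s)-\Av\Phi\|\le\frac{2|s|_1}{Km}\,\sup\|\Phi\|.
\end{equation}
Let $\Delta_sF(x)=F(x+s)-F(x)$, and for $F\in\cF$ put
\[ u(F)=\Av(\Delta_{e_1}F+i\Delta_{e_2}F),\qquad v(F)=\Av\Delta_{e_3}F. \]

\begin{lemma}[Three estimates]\label{l:three}
With the above notation:
\begin{enumerate}[\rm(1)]
\item $\|u(F)+\zeta_jv(F)\|\le M(m)+40/K$ for all $F\in\cF$ and $j=0,1,2$;
\item $\|v(F)\|\ge h(K^2m)/(K^2m)-4/K$ for all $F\in\cF$;
\item $M(K^3m)\le\sup_{F\in\cF}\|u(F)\|+4/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\sigma(p)=(p,\lambda_j(p))\in\Z^3$ and let
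\[ \Phi=\Delta_{\sigma(e_1)}F+i\Delta_{\sigma(e_2)}F, \]
so that $\sup\|\Phi\|\le4$. For $x\in\Z^3$ let $G_x(p)=F(x+\sigma(p))$. By (T2) and (T3), the map $G_x$ is within distance $1$ of $F'(\cdot,0)$ for some $F'\in\cF$. Therefore \eqref{e:stable} gives
\[ \Big\|\frac1{m^2}\sum_{p\in Q_m}\Phi(x+\sigma(p))\Big\|=\|D_m(G_x)\|\le M(m)+\frac4m\le M(m)+\frac4K. \]
Average over $x\in B$. Since $|\sigma(p)|_1\le4m$ for $p\in Q_m$, it follows from \eqref{e:shift} that
\[ \|\Av\Phi\|\le M(m)+\frac4K+\frac{32}K. \]
It remains to compare $\Av\Phi$ with $u(F)+\zeta_jv(F)$. For $l=1,2$ we have $\sigma(e_l)=e_l+\alpha_le_3$, where $\alpha_l=\lambda_j(e_l)\in\{0,\pm1\}$. Thus
\[ \Delta_{\sigma(e_l)}F(x)=\Delta_{e_l}F(x)+\alpha_l\,\Delta_{e_3}F(x+s_l), \]
where $s_l=e_l-e_3$ if $\alpha_l=-1$ and $s_l=e_l$ otherwise. By \eqref{e:shift}, the average of the last term is within $4/(Km)$ of $\alpha_lv(F)$. As $\zeta_j=\alpha_1+i\alpha_2$, we conclude that $\Av\Phi$ is within $8/(Km)\le4/K$ of $u(F)+\zeta_jv(F)$.

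(2) Telescoping in the vertical direction shows that $v(F)$ is the average over $p\in Q_{Km}$ of the vectors
\[ \frac{F(p,K^2m)-F(p,0)}{K^2m}. \]
Since $|p|_1\le2Km$, each of these is within $4/K$ of the vector corresponding to $p=0$. That vector has norm at least $h(K^2m)/(K^2m)$.

(3) Let $n=K^3m$ and $F\in\cF$. For $0\le z<K^2m$ the map $F(\cdot,z)$ is within distance $K^2m$ of $F(\cdot,0)$, so $D_n(F(\cdot,z))$ is within $4/K$ of $D_n(F(\cdot,0))$ by \eqref{e:stable}. The average of $D_n(F(\cdot,z))$ over these $z$ is the average of $\Delta_{e_1}F+i\Delta_{e_2}F$ over $Q_n\times\{0,\dots,K^2m-1\}$. This set is a disjoint union of translates of $B$, so by (T2) the average is a convex combination of vectors $u(F')$ with $F'\in\cF$.
\end{proof}

\subsection{Iterating over scales}

Suppose now that $X$ is complex uniformly convex, and let $0<\eta\le1$. There is $\gamma=\gamma(\eta)>0$ such that for all $u,w\in X$ and $0<R\le3$,
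\begin{equation}\label{e:gamma}
\|w\|\ge\frac\eta6\ \text{ and }\ \sup_{|\zeta|\le1}\|u+\zeta w\|\le R\quad\Longrightarrow\quad\|u\|\le R-\gamma.
\end{equation}
Indeed, the hypotheses imply that $R\ge\|w\|\ge\eta/6$ and $\|w\|\ge\eta R/18$, so we may take $\gamma=\delta(\eta/18)\,\eta/6$. When $X=L^1$, Lemma \ref{l:L1} gives $\|u\|\le R-\|w\|^2/(8R)$, so we may take $\gamma=\eta^2/864$.

\begin{proposition}\label{p:planes}
Let $K\ge\max\{40,\,8/\eta,\,88/\gamma\}$ be an integer and let $J=\lfloor4/\gamma\rfloor+1$. Then $h(n)<\eta n$ for some $n\in\{K^3,K^6,\dots,K^{3J}\}$. In particular, every tilting family of dimension $2$ in $X$ is degenerate.
\end{proposition}

\begin{proof}
We claim that if $m\ge K$ and $h(K^2m)\ge\eta K^2m$, then
\begin{equation}\label{e:drop}
M(K^3m)\le M(m)-\gamma/2.
\end{equation}
Let $F\in\cF$, and put $R=M(m)+40/K\le3$ and $w=v(F)/3$. The convex hull of the $\zeta_j$ contains the disc of radius $\frac13$, so Lemma \ref{l:three}(1) and the convexity of the norm give $\|u(F)+\zeta w\|\le R$ for all $|\zeta|\le1$. By Lemma \ref{l:three}(2) we have $\|v(F)\|\ge\eta-4/K\ge\eta/2$, so $\|w\|\ge\eta/6$. Hence $\|u(F)\|\le R-\gamma$ by \eqref{e:gamma}. This holds for every $F$, so Lemma \ref{l:three}(3) yields
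\[ M(K^3m)\le M(m)-\gamma+44/K, \]
and \eqref{e:drop} follows from the choice of $K$.

If $h(K^{3l})\ge\eta K^{3l}$ for all $l=1,\dots,J$, then we can apply \eqref{e:drop} with $m=K,K^4,\dots,K^{3J-2}$ in turn. We get $M(K^{3J+1})\le2-J\gamma/2<0$, which is absurd. This proves the first assertion. The second follows because $\eta$ can be taken arbitrarily small and $K$ arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:L1} and Theorem \ref{t:quant}(2)]
By Corollary \ref{c:family}, the group $\Gamma$ and each of its asymptotic cones contain a non-degenerate tilting family of dimension $2$. By Lemma \ref{l:push} and Proposition \ref{p:planes}, none of these spaces embeds quasi-isometrically in a complex uniformly convex Banach space. This proves Theorem \ref{t:L1} and the assertion about cones.

Now let $f\colon\Gamma\to L^1$ be Lipschitz. We may rescale $f$ so that the family $\{f\circ F_g\}$ has $L=1$. Its height function is at least $\rho_f(cn)$, where $|e^n|\ge cn$. For $0<\eta\le\frac12$ apply Proposition \ref{p:planes} with $\gamma=\eta^2/864$ and $K=\lceil10^5\eta^{-2}\rceil$. We obtain $n\ge K^3$ such that
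\[ \rho_f(cn)<\eta n\qquad\text{and}\qquad\log n\le C\eta^{-2}\log(1/\eta), \]
where $C\geq 1$ is an absolute constant. The function $t/\log t$ is increasing for $t\ge 3$, so the second inequality implies that $\log n/\log\log n\le C\eta^{-2}$. Thus
\[ \frac{\rho_f(cn)}{n}\le\sqrt{\frac{C\log\log n}{\log n}}. \]
As $\eta\to0$ we have $n\to\infty$, and the theorem follows.
\end{proof}

\section{Problem list}\label{s:last}

A tilting family of dimension $k$ built as in Section \ref{s:tilting} uses one generator for the vertical direction and $k+1$ for the tilts, and we need one more to pass from $\aut$ to $\out$. This leaves three groups whose status we have not fully determined.

\begin{question}
Does $\out(F_3)$ embed quasi-isometrically in a $\CAT$ space, or in a finite product of hyperbolic spaces? Do $\out(F_3)$, $\aut(F_3)$ and $\out(F_4)$ embed quasi-isometrically in $L^1$?
\end{question}

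The integral condition in Theorem \ref{t:quant}(1) is the same one that governs maps from a regular tree to Hilbert space \cite{Tes}. It allows the word metric to be recovered up to a logarithmic factor.

\begin{question}
Is Theorem \ref{t:quant}(1) sharp? For example, given $\varepsilon>0$, is there a Lipschitz map from $\outN$ to Hilbert space with $\rho_f(r)\ge r/(\log r)^{1/2+\varepsilon}$ for large $r$?
\end{question}

The construction of Section \ref{s:tilting} makes sense for every $k$, and it may be that larger values of $k$ exclude further targets.

\begin{question}
For large $N$, does $\outN$ embed quasi-isometrically in any Banach space of finite cotype?
\end{question}

Finally, our argument depends on the linear growth of $|\ad_a^n|$. The orbits of $\langle\ad_a\rangle$ are bounded in the free factor graph $\AF$, and the orbits of its image in $\outN$ grow at most logarithmically in the Lipschitz metric on Outer space. So a distance formula remains possible for these spaces.

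\begin{question}
Does Outer space, with the symmetrised Lipschitz metric, embed quasi-isometrically in a finite product of hyperbolic spaces? Does $\AF$?
\end{question}

\end{document}
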